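\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\ind}{\mathbf 1}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\tf}{\textsc{f}}
\newcommand{\tg}{\textsc{g}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\gep}{\varepsilon}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Low}{\mathrm{Low}}

\begin{document}

\title[First order depinning at weak disorder]{First order depinning at weak disorder: exact scaling functions, the critical curve and the fate of the big jump}
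\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the weak disorder behavior of the pinning (Poland--Scheraga) model for every loop exponent $\alpha>1$, the range in which the homogeneous transition is of first order. Three regimes appear as the disorder strength $\beta$ tends to zero. In the first one the jump of the contact density is rounded, with the scaling function of the random field Ising chain. In the second one the free energy is a power of $\beta$ with a continuously varying exponent. In the third one, a window around the critical point, the logarithm of the free energy is given by the blow-up time of the Kosterlitz--Thouless equations. This establishes at weak disorder, for the model itself and with explicit constants, the renormalization flow predicted on the basis of hierarchical and toy models. It also shows that the second term of the critical curve is $-C\beta^{2+(\alpha-1)/(\alpha+1)}$, with $C$ explicit.

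For the generalized pinning models of Giacomin and Havret we then show what becomes of the big jump. It breaks into loops of mean length of order $\beta^{-2}\log^2(1/\beta)$, and we compute their density.
\end{abstract}

\maketitle

\section{Introduction of the model and results}

\subsection{Disorder, first order depinning and big jumps}
A polymer attracted by a defect line alternates between contacts and loops, and so do the two strands of DNA in the Poland--Scheraga description \cite{GB}. Suppose that a loop of length $n$ has a weight of order $n^{-1-\alpha}$ with $\alpha>1$. The homogeneous model then has a first order transition, at which the contact density jumps from $0$ to some $\rho_c>0$. The density can be held inside $(0,\rho_c)$, by conditioning or by a nonlinear energy such as that of circular DNA. In that case one loop, the \emph{big jump}, occupies a positive fraction of the system \cite{GH}.

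The following is known about the effect of a disorder of strength $\beta>0$.
\begin{itemize}
\item The transition is no longer of first order: the free energy vanishes at least quadratically at the critical point $h_c(\beta)$ \cite{GT06}.
\item The limit of $h_c(\beta)/\beta^2$ as $\beta\searrow0$ has been computed \cite{BCPSZ}. On the length scale $\beta^{-2}$ the partition function converges to the exponential of a Brownian motion \cite{CSZ}, a limit that does not depend on $\alpha$ and carries no information on the transition.
\item The big jump disappears \cite{GH}, and the largest loop in a system of size $N$ is $O(\log N)$ \cite{GZ}.
\end{itemize}

These results rule out the homogeneous picture without saying what takes its place. Two questions are raised in \cite{GH}.
\begin{enumerate}
\item \emph{How does the free energy vanish?} From hierarchical and toy models, Tang and Chat\'e \cite{TC} and Derrida and Retaux \cite{DR} predicted a renormalization flow of Kosterlitz--Thouless type, hence a free energy $\exp(-c/\sqrt{h-h_c})$. A strong disorder argument gives instead $\exp(-c/(h-h_c))$ \cite{Mon}. The exponent $1/2$ has been proved for the toy model \cite{CDDHLS}, and a continuous time toy model has been solved exactly \cite{HMP}.
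\item \emph{Why does the Harris criterion fail for the big jump?} The criterion predicts that disorder is irrelevant or marginal for the big-jump transition, which is nevertheless destroyed for every $\alpha>1$; see \cite[Rem.~1.9]{GH}.
\end{enumerate}
We answer both questions in the limit of weak disorder.

\subsection{The model}
Let $\tau$ be a renewal process with $\tau_0=0$, law $\bP$ and inter-arrival distribution $K(n):=\bP(\tau_1=n)$. We assume that $\sum_{n\ge1}K(n)=1$, that $K(n)>0$ for all $n\geq 1$, and that
\begin{equation}
K(n)\sim C_Kn^{-1-\alpha},\qquad \alpha>1 .
\end{equation}
Set $\mu:=\bE[\tau_1]\in(1,\infty)$ and $\rho_c:=1/\mu$. The disorder $(\omega_n)_{n\ge0}$ is IID with law $\bbP$. It is centered, has unit variance and has all exponential moments. The partition function and the free energy are
\begin{equation}\label{eq:Z}
Z_{N,\omega,\beta,h}:=\bE\Big[e^{\sum_{n=1}^N(\beta\omega_n+h)\ind_{n\in\tau}}\ind_{N\in\tau}\Big],
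\qquad
\tf(\beta,h):=\lim_{N\to\infty}\frac1N\log Z_{N,\omega,\beta,h}.
\end{equation}
The limit exists a.s.\ and in $L^1$. It is convex and non decreasing in $h$, and it vanishes if and only if $h\le h_c(\beta)$ \cite{GB}. It is $C^\infty$ for $h>h_c(\beta)$ \cite{GTalea}.

The generalized model of \cite{GH} is obtained by inserting in \eqref{eq:Z} the factor
\[
\Psi(m,N)=Q(m,N)e^{NH(m/N)},\qquad m=|\tau\cap(0,N]| .
\]
Here $H:[0,1]\to\bbR\cup\{-\infty\}$ is concave, continuous, and real analytic in $(0,1)$. The prefactor satisfies $0\le Q\le e^{o(N)}$ uniformly in $m$, and $Q\ge e^{-o(N)}$ when $m/N$ stays in a compact subset of $(0,1)$. We write $\bP^\Psi_{N,\omega,\beta,h}$ for the Gibbs measure and $\tf_H$ for the free energy. By \cite[Th.~1.2]{GH},
\begin{equation}\label{eq:var}
\begin{gathered}
\tf_H(\beta,h)=\sup_{\rho\in[0,1]}\big(h\rho+H(\rho)+\tg(\beta,\rho)\big),\\
\text{where}\quad
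\tg(\beta,\rho)=\inf_{h'}\big(\tf(\beta,h')-\rho h'\big).
\end{gathered}
\end{equation}
The \emph{big-jump phase} is the interval $-H'(0)<h<-H'(\rho_c)$. For such $h$ let $\rho_h\in(0,\rho_c)$ solve $H'(\rho_h)=-h$. Then $\tf_H(0,h)=h\rho_h+H(\rho_h)$, and at $\beta=0$ a single loop covers a fraction $1-\rho_h/\rho_c$ of the system \cite[Th.~1.3 and 1.5]{GH}.

\subsection{Results}
We set $\theta:=1/(1+\alpha)$ and $\sigma:=\beta/\mu$, and we parametrize $h$ by
\begin{equation}
h_\beta(\kappa):=-\frac{\beta^2}2+(1-\kappa)\frac{\beta^2}{2\mu},\qquad\kappa\in\bbR .
\end{equation}
The relevant scales are
\begin{equation}
\gep:=\frac{C_K}{\mu}\,\sigma^{2(\alpha-1)},\qquad
\Lambda:=\log\frac1\gep,\qquad
\delta:=\frac{(4\gep)^{\theta/2}}{\Gamma(\theta)},
\end{equation}
where $\Gamma$ is Euler's function. Thus $\Lambda\sim2(\alpha-1)\log(1/\beta)$, and $\delta$ is a constant times $\beta^{(\alpha-1)/(\alpha+1)}$. The two scaling functions are
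\begin{equation}
\psi(t):=\frac{t}{1-e^{-2t}}\quad(t\in\bbR),\qquad
\Phi(y):=\int_0^\infty\frac{\dd w}{1-2yw+w^2}\quad(y<1),
\end{equation}
with $\psi(0)=1/2$. For $|y|<1$ one has $\Phi(y)=\arccos(-y)/\sqrt{1-y^2}$.

\begin{theorem}\label{th:main}
The following statements hold as $\beta\searrow0$.
\begin{enumerate}
\item \emph{Rounding of the jump.} If $\kappa_\beta\Lambda\to-2t\in\bbR$, then
\begin{equation}
\tf\big(\beta,h_\beta(\kappa_\beta)\big)\sim\frac{\sigma^2}{\Lambda}\,\psi(t).
\end{equation}
\item \emph{Rare stretches.} If $\kappa\in(0,\theta)$ is fixed, then
\begin{equation}
\tf\big(\beta,h_\beta(\kappa)\big)=\sigma^2\,\gep^{\frac{\kappa}{1-\kappa/\theta}+o(1)} .
\end{equation}
\item \emph{Critical window.} Let $\kappa=\theta(1+y\delta)$ with $y$ fixed. If $y<1$, then
\begin{equation}
\tf\big(\beta,h_\beta(\kappa)\big)=\exp\Big(-\frac{2\Phi(y)+o(1)}{\delta}\Big).
\end{equation}
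If $y>1$, then $\tf(\beta,h_\beta(\kappa))=0$ for $\beta$ small enough.
\end{enumerate}
\end{theorem}

Since $\tf(\beta,\cdot)$ is monotone, part (3) gives $h_c(\beta)=h_\beta\big(\theta(1+\delta+o(\delta))\big)$. This is our second result.

\begin{theorem}\label{th:hc}
As $\beta\searrow0$,
\begin{equation}
h_c(\beta)=-\frac{\beta^2}2+\frac{\alpha\,\beta^2}{2\mu(1+\alpha)}
-\big(1+o(1)\big)\frac{\theta\,(4C_K\mu^{1-2\alpha})^{\theta/2}}{2\mu\,\Gamma(\theta)}\;\beta^{2+\frac{\alpha-1}{\alpha+1}} .
\end{equation}
\end{theorem}

The terms of order $\beta^2$ are the result of \cite{BCPSZ}. The critical point of the generalized model is $h_c(\beta)-H'(0)$ \cite[Th.~1.7]{GH}, so Theorem~\ref{th:hc} applies to it as well.

We now turn to the big jump. Call a loop \emph{long} if its length exceeds $2\lceil\sigma^{-2}\rceil$. Let $\cN_N$ be the number of long loops in $[0,N]$ and $\cL_N$ their total length. Note that $\psi'$ is an increasing bijection from $\bbR$ to $(0,1)$.

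\begin{theorem}\label{th:jump}
Fix $h$ in the big-jump phase. Set $r:=\rho_h/\rho_c$ and define $t$ by $\psi'(t)=r$.
\begin{enumerate}
\item As $\beta\searrow0$,
\begin{equation}
\tf_H(\beta,h)=\tf_H(0,h)+\frac{\rho_h(1-\rho_c)}2\,\beta^2+\big(\psi(t)-rt+o(1)\big)\frac{\sigma^2}\Lambda .
\end{equation}
\item For every $\eta>0$ there is $\beta_0>0$ such that, for $\beta\in(0,\beta_0)$ and $\bbP$-a.s., the event
\begin{equation}\label{eq:loops}
\Big|\frac{\cL_N}N-(1-r)\Big|\le\eta,\qquad
\Big|\frac{\Lambda^2}{\sigma^2}\,\frac{\cN_N}N-\frac{t^2}{2\sinh^2t}\Big|\le\eta
\end{equation}
has $\bP^\Psi_{N,\omega,\beta,h}$-probability tending to one as $N\to\infty$. At $t=0$ the ratio $t^2/(2\sinh^2t)$ means $1/2$.
\end{enumerate}
\end{theorem}

Let us relate these statements to the two questions above.
\begin{itemize}
\item As $y\nearrow1$ we have $\Phi(y)\sim\pi/\sqrt{2(1-y)}$, which is the singularity predicted in \cite{TC,DR}. As $y\to-\infty$ we have $\Phi(y)\sim|y|^{-1}\log|y|$, and the exponent in Theorem~\ref{th:main}(2) diverges like $1/(\theta-\kappa)$. Up to a logarithm, this is the form proposed in \cite{Mon}. So each prediction describes a part of the phase diagram, and the square root is the one adjacent to the critical point.
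\item By Theorem~\ref{th:jump}, the long loops cover the same fraction of the system as the big jump did, but their mean length is of order $\Lambda^2/\sigma^2$. This is the Imry--Ma length, at which the fluctuations of the disorder pay for a loop. The Harris criterion examines the endpoint of the big-jump phase, whereas the instability is present at every interior point. The exponent of the big-jump transition plays no role in it.
\item All the limits depend on $K$ only through $\alpha$, $\mu$ and $C_K$, and on the disorder only through its first two moments.
\end{itemize}

\begin{rem}
In Theorem~\ref{th:main}(3) the limit $\beta\searrow0$ is taken at fixed $y\ne1$. We make no claim about the limit $h\searrow h_c(\beta)$ at fixed $\beta$.
\end{rem}

\subsubsection*{Organization of the paper}
\begin{itemize}
\item Section~\ref{sec:ideas} explains the strategy and gives two finite volume bounds.
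\item Section~\ref{sec:short} compares the model without long loops to a random walk.
\item Section~\ref{sec:scale} contains the renormalization step, as an upper and a lower bound.
\item Section~\ref{sec:init} computes the initial condition of the renormalization flow.
\item Section~\ref{sec:window} proves Theorem~\ref{th:main}(3), and hence Theorem~\ref{th:hc}.
\item Section~\ref{sec:away} proves parts (1) and (2) of Theorem~\ref{th:main}.
\item Section~\ref{sec:jump} proves Theorem~\ref{th:jump}.
\end{itemize}

\section{From Brownian rises to the Kosterlitz--Thouless flow}\label{sec:ideas}

For a finite nonempty set $A=\{a_1<\dots<a_k\}$ of sites let
\[
w(A):=\prod_{i=1}^ke^{\beta\omega_{a_i}+h}\prod_{i=1}^{k-1}K(a_{i+1}-a_i).
\]
Let $Z_{i,j}$ be the sum of $w(A)$ over the sets with $\min A=i$ and $\max A=j$. Our main objects are
\begin{equation}
Y_L:=\sum_{0<i\le j\le L}Z_{i,j},\qquad K_0(L):=C_KL^{-1/\theta},\qquad W_L:=K_0(L)Y_L .
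\end{equation}
So $W_L$ compares the gain from visiting a block of length $L$ with the cost of a loop of that length. We will often use the identity
\begin{equation}\label{eq:WY}
W_L=\gep\,(\sigma^2L)^{-1/\theta}\,\mu\sigma^4Y_L .
\end{equation}

\subsection{The heuristic picture}
Measure lengths in units of $\sigma^{-2}$. A stretch without long loops contributes the exponential of the increment of $B_s-\kappa s/2$, where $B$ is a Brownian motion. A loop of length $s$ has weight $\gep s^{-1/\theta}$.

If $\kappa$ is of order $1/\Lambda$, the relevant loops all cost $\Lambda$ to leading order. The polymer then selects the rises of the Brownian path that are larger than $\Lambda$. This is the ground state problem of the random field Ising chain \cite{FLM,CGH,Col}, and it produces $\psi$.

If $\kappa>0$, rises of height $\log v$ have a density of order $v^{-\kappa}$. Hence $\bbP(W_L>w)\approx g\,w^{-\theta(1+x)}$, where $x=\kappa/\theta-1$. Now multiply $L$ by $b$. The blocks with one good sub-block multiply $g$ by $b^{-x}$. The blocks with two good sub-blocks multiply the tail by $1+\theta g\log b\log w$, which amounts to lowering $x$ by $g\log b$. In the time variable $\log L$ we get
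\begin{equation}\label{eq:KT}
\dot x=-g,\qquad \dot g=-xg .
\end{equation}
The initial condition turns out to be $(x,g)=(y\delta,\delta^2/2)$. The free energy is then about $1/L$, for the scale $L$ at which the solution blows up.

Equations \eqref{eq:KT}, and the exponential profile of $\log W_L$ behind them, are those of \cite{TC} and \cite[(32)--(34)]{DR}. Our task is to prove them for the model on the line, with a relative error $o(\delta)$ on $g$ at each of about $1/\delta$ steps. For the upper bound we refine the fractional moment and coarse graining method \cite{DGLT,Ton}. We propagate a bound on the whole function $s\mapsto\bbE\min(sW_L,1)$ instead of one moment, and we keep track of the extent of each cluster of contacts. As a result, no constant is lost in the linear term.

\subsection{Finite volume bounds}
Part (2) of the next lemma is the rare stretch strategy of \cite{BG,GT06}.

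\begin{lemma}\label{lem:fv}
There is $C_0$, depending only on $K$, such that for every $L\geq1$:
\begin{enumerate}
\item $\bbE\log Y_L-C_0\log(2L)\le L\,\tf(\beta,h)\le\bbE\log(1+Y_L)$;
\item if $\bbP(W_L\ge w)\ge p>0$, then
$L\,\tf(\beta,h)\ge p\big(\log w-\theta^{-1}\log(2/p)-C_0\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut the system into blocks of length $L$. Since $K\le1$, the variable $1+Y_{nL}$ is at most a product of $n$ independent copies of $1+Y_L$. As $Z_{N,\omega,\beta,h}\le Y_N$, this gives the upper bound in (1). For the lower bound keep the sets that meet every block, and use $K(n)\ge cK_0(n)$.

For (2), call a block good if its copy of $W_L$ is at least $w$. By independent thinning we may assume that this has probability exactly $p$. Keep the sets that meet the good blocks and no others. A loop between good blocks whose indices differ by $d$ has weight at least $cK_0(L)(d+1)^{-1/\theta}$. The differences $d$ are IID and geometric, so $\bbE\log(d+1)\le\log(2/p)$. The law of large numbers concludes the proof.
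\end{proof}

\section{Short loops and a random walk}\label{sec:short}

From now on $h=h_\beta(\kappa)$, where $\kappa$ may depend on $\beta$ but stays bounded, and $\beta$ is small. We fix $M\ge1$ and set $\ell:=\lceil M\sigma^{-2}\rceil$. We also fix exponents
\[
\frac{\alpha-1}{\alpha+1}<\gamma<\gamma'<\min\big(1,2(\alpha-1)\big),
\]
so that $\beta^\gamma=o(\delta\Lambda^{-p})$ for every $p$. Constants $c$ and $C$ may depend on $M$ and on other fixed parameters, but never on $\beta$.

Let $\widehat Z_{i,j}$ be the part of $Z_{i,j}$ in which all loops have length at most $2\ell$. Define
\[
\xi_n:=e^{\beta\omega_n+h}-1,\qquad X_n:=\log(1+\xi_n/\mu),\qquad S_n:=X_1+\dots+X_n .
\]
Taylor expansion gives $\bbE X_1=-\kappa\sigma^2/2+O(\beta^3)$ and $\bbE X_1^2=\sigma^2+O(\beta^3)$. It also gives, locally uniformly in $\lambda\in\bbR$,
\begin{equation}\label{eq:m}
m(\lambda):=\bbE e^{\lambda X_1}=1+\tfrac12\lambda(\lambda-\kappa)\sigma^2+O(\beta^3).
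\end{equation}
In particular, if $\kappa$ converges, then $s\mapsto S_{\lfloor s\sigma^{-2}\rfloor}$ converges in law to $B_s-\kappa s/2$.

For $\lambda\in[0,1]$ and a finite interval $I$, the \emph{tilted law} $\bbQ_{\lambda,I}$ has density $\prod_{n\in I}e^{\lambda X_n}/m(\lambda)$ with respect to $\bbP$. The law $\bbP$ is the case $\lambda=0$. Under every tilted law the $\xi_n$ are independent, with mean $O(\beta^2)$ and $L^p$ norm $O(\beta)$ for every $p$. For $n\in I$, the variable $X_n$ has mean $(\lambda-\kappa/2)\sigma^2+O(\beta^3)$, variance $\sigma^2+O(\beta^3)$ and third absolute moment $O(\beta^3)$.

\begin{proposition}\label{prop:walk}
Let $\cG$ be the event that
\begin{equation}\label{eq:good}
\big|\log(\mu\widehat Z_{i,j})-(S_j-S_i)\big|\le\beta^\gamma\,\frac{j-i}\ell
\quad\text{whenever }\ 0\le i,\ \ i+\ell\le j\le\beta^{-4}.
\end{equation}
For every $p$ we have $\bbQ(\cG^c)=O(\beta^p)$, uniformly over tilted laws $\bbQ$. Moreover $Z_{i,j}$ and $e^{\pm(S_j-S_i)}$ are bounded in $L^p(\bbQ)$, uniformly in $\beta$, in $\bbQ$ and in $0\le j-i\le4\ell$.
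\end{proposition}

\begin{proof}
\emph{Step 1: lengths of order $\ell$.} Take $i=0$ and $1\le n\le4\ell$; other starting points are treated identically. Norms are in $L^p(\bbQ)$ with $p\ge2$. The bound on $e^{\pm S_n}$ follows from \eqref{eq:m}.

Let $u(n):=\bP(n\in\tau)$ and $v(n):=u(n)-1/\mu$. We use the classical estimate $|v(n)|\le Cn^{1-\alpha}$ \cite{Rog,Fre}. It implies that $V:=\sum_{n\le4\ell}v(n)^2$ satisfies $\beta\sqrt V\le C\beta^{\gamma'}$.

Write $Z_{0,n}=(1+\xi_0)z_n(1+\xi_n)$ and $e_n:=e^{S_{n-1}}/\mu$. Expanding the products over sites according to the last factor $\xi_k$ gives
\[
z_n=u(n)+\sum_{k=1}^{n-1}\xi_kz_ku(n-k),\qquad
e_n=\frac1\mu+\frac1\mu\sum_{k=1}^{n-1}\xi_ke_k .
\]
Hence $D_n:=z_n-e_n$ satisfies
\[
D_n=v(n)+\sum_{k=1}^{n-1}\xi_k\big(D_ku(n-k)+e_kv(n-k)\big).
\]
If $H_k$ depends only on $\omega_1,\dots,\omega_{k-1}$, then
\[
\Big\|\sum_{k\le4\ell}\xi_kH_k\Big\|^2\le C\beta^2\sum_{k\le4\ell}\|H_k\|^2 .
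\]
This follows from the inequalities of Burkholder and Minkowski for the centered part of $\xi_k$, and from Cauchy--Schwarz and $\beta^2\ell\le C$ for its mean. Therefore
\[
\|D_n\|^2\le Cv(n)^2+C\beta^2\sum_{k<n}\|D_k\|^2+C\beta^2V .
\]
Gronwall's lemma gives $\sum_{k\le4\ell}\|D_k\|^2\le CV$, and then $\|D_n\|\le C|v(n)|+C\beta\sqrt V$. So $Z_{0,n}$ is bounded in every $L^p$, and $\|Z_{0,n}-e^{S_n}/\mu\|\le C\beta^{\gamma'}$ if $n\ge\ell$.

Singling out one loop longer than $2\ell$, we also have
\[
\|Z_{0,n}-\widehat Z_{0,n}\|\le\sum_{j'-j>2\ell}\|Z_{0,j}\|\,K(j'-j)\,\|Z_{j',n}\|\le C\ell^{1-\alpha}\le C\beta^{\gamma'}.
\]
Since $p$ is arbitrary, Markov's inequality and a union bound show the following. Outside an event of probability smaller than any power of $\beta$, the left-hand side of \eqref{eq:good} is at most $\beta^\gamma/2$ for all $i\le\beta^{-4}$ and $\ell\le j-i\le4\ell$.

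\emph{Step 2: gluing.} Assume that these local bounds hold and fix $i$. Let $r_k$ be the maximum of the left-hand side of \eqref{eq:good} over $j\in[i+\ell,i+k\ell]$, so that $r_4\le\beta^\gamma/2$. For $k\ge4$ put $n=i+k\ell$ and $i'=n-3\ell$, and let $j\in(n,n+\ell]$. Decomposing according to the last point up to $n$, we get
\[
\widehat Z_{i,j}=\sum_{n-2\ell<j'\le n}\widehat Z_{i,j'}G_{j',j},\qquad
\widehat Z_{i',j}=\sum_{n-2\ell<j'\le n}\widehat Z_{i',j'}G_{j',j},
\]
with the same coefficients $G_{j',j}\ge0$. For each $j'$ in the sums, $\log(\widehat Z_{i,j'}/\widehat Z_{i',j'})$ is within $r_k+\beta^\gamma/2$ of $S_{i'}-S_i$. The same is therefore true of $\log(\widehat Z_{i,j}/\widehat Z_{i',j})$. The local bound for $(i',j)$ now gives $r_{k+1}\le r_k+\beta^\gamma$, and \eqref{eq:good} follows.
\end{proof}

For arbitrarily long stretches we use a change of measure, as in \cite[Sec.~2]{BCPSZ}. For $q\ge0$ set
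\begin{equation}
\Xi_q:=\mu\sigma^4\sum_{0<i\le\ell}\ \sum_{\substack{q\ell<j\le(q+1)\ell\\ j\ge i}}\widehat Z_{i,j}.
\end{equation}

\begin{lemma}\label{lem:frac}
For $\lambda\in(0,1)$, $q\ge0$, $n=(q+1)\ell$ and every event $\cA$,
\[
\bbE[\Xi_q^\lambda;\cA]\le C\exp\Big(\big(\tfrac12\lambda(\lambda-\kappa)+C\beta^\gamma\big)\sigma^2n\Big)\,\bbQ_{\lambda,(0,n]}(\cA)^{1-\lambda}.
\]
\end{lemma}

\begin{proof}
By H\"older's inequality,
\[
\bbE[\Xi_q^\lambda;\cA]\le\bbE\big[\Xi_qe^{(\lambda-1)S_n}\big]^\lambda\,\big(m(\lambda)^n\,\bbQ_{\lambda,(0,n]}(\cA)\big)^{1-\lambda}.
\]
Let $e^f:=m(\lambda)/m(\lambda-1)$, so that $f=O(\beta^2)$. Since $\xi_1=\mu(e^{X_1}-1)$,
\[
z:=\frac{\bbE[(1+\xi_1)e^{(\lambda-1)X_1}]}{m(\lambda-1)}=1+\mu(e^f-1)=1+\mu f+O(\beta^4).
\]
The expectation $\bbE[\widehat Z_{i,j}e^{(\lambda-1)S_n}]$ equals $m(\lambda-1)^n$ times a homogeneous partition function, with weight $z$ per contact and loops of length at most $2\ell$. Put $f':=f+\beta^{2+\gamma}$. Since $|f'|\ell\le C$,
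\[
\sum_{k\le2\ell}K(k)e^{-f'k}\le1-\mu f'+C\beta^2\sum_{k>2\ell}kK(k)+C\beta^4\sum_{k\le2\ell}k^2K(k).
\]
The last two terms are $O(\beta^{2+\gamma'})$. Thus $k\mapsto zK(k)e^{-f'k}\ind_{k\le2\ell}$ has total mass at most one, and the homogeneous partition function is at most $ze^{f'(j-i)}\le Ce^{f'n}$. Summing over $i$ and $j$ gives $\bbE[\Xi_qe^{(\lambda-1)S_n}]\le Cm(\lambda)^n\exp(\beta^{2+\gamma}n)$. We conclude with \eqref{eq:m}.
\end{proof}

\section{One change of scale}\label{sec:scale}

The results of this section hold for all $\beta$ and $h$. We write $\varphi(s):=\min(s,1)$. This function is subadditive, and
\begin{equation}\label{eq:mix}
s^\lambda=\lambda(1-\lambda)\int_0^\infty\varphi(sw)\,w^{-1-\lambda}\dd w\qquad\text{for }\lambda\in(0,1).
\end{equation}
Let $\varpi_+(L)$ and $\varpi_-(L)$ be the supremum and the infimum of $K(n)/K_0(n)$ over $n\ge L$. Both tend to one as $L\to\infty$.

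\subsection{The upper bound}
The $L$-block with index $q$ is $(qL,(q+1)L]$. A set is \emph{$L$-connected} if any two consecutive points of it lie in the same $L$-block or in adjacent ones. Let $W_{L,q}$ be $K_0(L)$ times the sum of $w(A)$ over the $L$-connected sets that start in block $0$ and end in block $q$. In particular $W_{L,0}=W_L$. For $z\ge1$ define a measure on $(0,\infty)$ and its transform by
\[
\nu_{L,z}:=\sum_{q\ge0}z^q\,\bbP(W_{L,q}\in\cdot\,),\qquad
a_{L,z}(s):=\int\varphi(sw)\,\nu_{L,z}(\dd w).
\]
Since $\bbE\varphi(sW_{L,q})\le\min(1,z^{-2q}a_{L,z^2}(s))$, we have
\begin{equation}\label{eq:sat}
a_{L,z}(s)\le C_z\,a_{L,z^2}(s)^{1/2}\qquad\text{for }z>1 .
\end{equation}

\begin{lemma}\label{lem:cg}
Let $b\ge2$ be an integer and $z\ge1$. Set $z':=e^{(z-1)/b}$, $c_d:=\varpi_+(L)d^{-1/\theta}$ and
\[
(Tf)(s):=\sum_{d=1}^{2b}(z')^{d+1}\int f(sc_dw)\,\nu_{L,z'}(\dd w).
\]
Then $a_{bL,z}(s)\le b\sum_{k\ge0}(T^ka_{L,z'})(sb^{-1/\theta})$ for all $s>0$.
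\end{lemma}

\begin{proof}
A $bL$-connected set splits uniquely into maximal $L$-connected pieces $A_0,\dots,A_k$. Suppose that $A_0$ starts in the $L$-block $i\in\{0,\dots,b-1\}$, and that $A_r$ spans $q_r+1$ blocks. Let $d_r\in[1,2b]$ be the number of empty blocks between $A_{r-1}$ and $A_r$. The loop joining these two pieces has weight at most $K_0(L)c_{d_r}$. The set ends in the $bL$-block $\lfloor(i+D)/b\rfloor$, where $D:=\sum_rq_r+\sum_r(d_r+1)$.

The sets with given $i$, $k$, $(q_r)$ and $(d_r)$ therefore contribute at most
\[
b^{-1/\theta}\prod_{r=0}^kW^{(r)}\prod_{r=1}^kc_{d_r}
\]
to $W_{bL,\lfloor(i+D)/b\rfloor}$. Here the $W^{(r)}$ are copies of $W_{L,q_r}$. They are independent, because they depend on disjoint blocks. We use the subadditivity of $\varphi$ and take expectations. It remains to sum over $i$. If $D=nb+j$ with $0\le j<b$, then
\[
\frac1b\sum_{i=0}^{b-1}z^{\lfloor(i+D)/b\rfloor}=z^n\Big(1+(z-1)\frac jb\Big)\le(z')^D .\qedhere
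\]
\end{proof}

We say that $\Up(L,g,x)$ holds if
\begin{equation}
a_{L,2}(s)\le\frac g{1-\theta}\,s^{\theta(1+x)}\qquad\text{for all }s>0 .
\end{equation}

\begin{lemma}\label{lem:up}
For every $\eta\in(0,1)$ there are an integer $b\geq3$ and constants $g_*,L_*>0$ with the following property. If $L\ge L_*$, $0<g\le g_*$ and $|x|\le g_*$, then $\Up(L,g,x)$ implies $\Up(bL,g',x')$, where
\begin{equation}\label{eq:upflow}
x'=x-(1+\eta)\,g\log b,\qquad g'=g\,b^{-x'}\big(1+g^{2/3}\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof constants may depend on $\eta$ and $b$, and $g_*$ is chosen last. Set
\[
\kappa_1:=\theta(1+x),\qquad\kappa_2:=\theta(1+x'),\qquad\Delta:=\kappa_1-\kappa_2=(1+\eta)\theta g\log b .
\]
Also set $\lambda:=3\theta/4$ and $\zeta:=(g/(1-\theta))^{1/\kappa_1}$.

We apply Lemma~\ref{lem:cg} with $z=2$, so that $z'=e^{1/b}\le\sqrt2$. Let $\nu$ be the image of $\nu_{L,z'}$ under $w\mapsto w/\zeta$, and let $a(s):=\int\varphi(sw)\nu(\dd w)$. By the hypothesis and \eqref{eq:sat},
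\begin{equation}\label{eq:a}
a(s)\le\min\big(s^{\kappa_1},Cs^{\kappa_1/2}\big)\le Cs^\lambda .
\end{equation}
In the rescaled variable the operator becomes
\[
(Tf)(s)=\sum_{d=1}^{2b}e^{(d+1)/b}\int f(s\zeta c_dw)\,\nu(\dd w).
\]
Put $f_n:=\sum_{k=0}^nT^ka$ and $E:=1+g^{2/3}/2$. We claim that
\begin{equation}\label{eq:claim}
f_n(s)\le E\,s^{\kappa_2}\qquad\text{for all }n\ge0\text{ and }s>0 .
\end{equation}
Given the claim, Lemma~\ref{lem:cg} yields $a_{bL,2}(s)\le bE(\zeta sb^{-1/\theta})^{\kappa_2}$. Since $\zeta^{\kappa_2}\le\zeta^{\kappa_1}(1+Cg\log(1/g))$, the lemma follows.

\emph{The case $s\ge1$.} By \eqref{eq:mix} and the first bound in \eqref{eq:a} we have $\int w^\lambda\nu(\dd w)\le C$. So $T$ multiplies the function $s^\lambda$ by a factor at most $C\zeta^\lambda\le Cg^{0.7}$. Hence, for all $s>0$,
\begin{equation}\label{eq:fn}
f_n(s)\le a(s)+Cg^{0.7}s^\lambda\le Cs^\lambda .
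\end{equation}
For $s\ge1$, \eqref{eq:a} gives $a(s)\le(1+C\Delta)s^{\kappa_2}$. So \eqref{eq:claim} holds in this range.

\emph{The case $s\le1$.} We use induction on $n$; the case $n=0$ is contained in \eqref{eq:a}. Consider the measure
\[
\bar\nu(\dd w):=\big(\kappa_1(1-\kappa_1)w^{-1-\kappa_1}\ind_{w>1}+Cw^{-1-\lambda}\ind_{w\le1}\big)\dd w .
\]
The integral $\int\varphi(sw)\bar\nu(\dd w)$ equals $s^{\kappa_1}-\kappa_1s+Cs/(1-\lambda)$ for $s\le1$, and it is at least $Cs^\lambda$ for $s\ge1$. So it dominates $a(s)$ if $C$ is large. Now $f_n$ is a positive mixture of the functions $s\mapsto\varphi(sw)$. By Fubini's theorem,
\[
\int f_n(rw)\,\nu(\dd w)\le\int f_n(rw)\,\bar\nu(\dd w)\qquad\text{for all }r>0 .
\]
Let $r\le1$. We use the induction hypothesis for $w\le1/r$ and \eqref{eq:fn} for $w>1/r$, and get
\[
\int f_n(rw)\,\nu(\dd w)\le E\,r^{\kappa_2}\Big(\kappa_1(1-\kappa_1)\frac{1-r^\Delta}\Delta+C\Big).
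\]
Take $r=s\zeta c_d$. Then $1-r^\Delta\le1-s^\Delta+C\Delta\log(1/g)$, and so
\begin{gather*}
Tf_n(s)\le E\,s^{\kappa_2}\,\Sigma\,\big(1-s^\Delta+Cg\log(1/g)\big),\\
\text{where}\quad
\Sigma:=\frac{\kappa_1(1-\kappa_1)}\Delta\sum_{d=1}^{2b}e^{(d+1)/b}(\zeta c_d)^{\kappa_2}.
\end{gather*}
As $g,x\to0$ and $L\to\infty$,
\[
\Sigma\longrightarrow\frac1{(1+\eta)\log b}\sum_{d=1}^{2b}\frac{e^{(d+1)/b}}d .
\]
The last sum is $\log b+O(1)$ as $b\to\infty$. We can therefore choose $b$, and then $L_*$ and $g_*$, so that $\Sigma\le1-\eta/4\le1/E$. Since $f_{n+1}=a+Tf_n$,
\[
\frac{f_{n+1}(s)}{E\,s^{\kappa_2}}\le\frac{s^\Delta}E+\frac{1-s^\Delta}E+Cg\log(1/g)\le1
\]
for $g_*$ small. This proves \eqref{eq:claim}.
\end{proof}

\subsection{The lower bound}
We say that $\Low(L,g,x,R)$ holds if
\begin{equation}
\bbP(W_L\ge w)\ge g\,w^{-\theta(1+x)}\qquad\text{for }1\le w\le e^R .
\end{equation}
This property is preserved when $g$ or $R$ decreases and when $x$ increases.

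\begin{lemma}\label{lem:low}
For every $\eta\in(0,1)$ there are an integer $b\geq3$ and constants $g_*,L_*>0$ with the following property. If $L\ge L_*$ and $g$, $|x|$ and $gR$ are at most $g_*$, then $\Low(L,g,x,R)$ implies $\Low(bL,g',x',R')$, where
\begin{equation}\label{eq:lowflow}
x'=x-(1-\eta)\,g\log b,\qquad g'=g\,b^{-x}(1-bg),\qquad R'=R-\frac3\theta\log b .
\end{equation}
\end{lemma}

\begin{proof}
Let $\kappa_1:=\theta(1+x)$. The $b$ copies of $W_L$ inside $(0,bL]$ can be coupled so as to dominate IID variables $V_1,\dots,V_b$ of the following form. With probability $1-g$ we have $V_i=0$. Otherwise $V_i=\min(P_i,e^R)$, where $\bbP(P_i\ge w)=w^{-\kappa_1}$ for $w\ge1$. For every $i$, and for $d=j-i\ge2$,
\[
W_{bL}\ge b^{-1/\theta}V_i,\qquad
W_{bL}\ge b^{-1/\theta}\varpi_-(L)(d+1)^{-1/\theta}V_iV_j .
\]
For $1\le v\le e^R$, the probability that $V_iV_j\ge v$, given that both factors are nonzero, is $v^{-\kappa_1}(1+\kappa_1\log v)$.

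Let $1\le w\le e^{R'}$. The thresholds that $V_i$ or $V_iV_j$ must exceed to ensure $W_{bL}\ge w$ lie in $[w,e^R]$. We sum over the disjoint events on which $\{i:V_i\ne0\}$ is a given singleton or a given pair, and obtain
\[
\bbP(W_{bL}\ge w)\ge(1-g)^bg\,b^{-x}w^{-\kappa_1}\Big(1+\kappa_1\varpi_-(L)^{\kappa_1}g\log w\sum_{d=2}^{b-1}\frac{1-d/b}{(d+1)^{1+x}}\Big).
\]
Choose $b$ large, and then $L_*$ large and $g_*$ small. The last factor is then at least $1+(1-\eta/2)\theta g\log b\log w$. Since $g\log w\le g_*$, this is at least $w^{(1-\eta)\theta g\log b}$.
\end{proof}

\section{The initial condition of the flow}\label{sec:init}

For $\kappa\in(0,1)$ let $A_s:=\int_0^se^{B_u-\kappa u/2}\dd u$. By Dufresne's identity \cite{Duf}, $2/A_\infty$ has the Gamma law with shape parameter $\kappa$. Hence
\begin{equation}\label{eq:duf}
\bbE A_\infty^{\kappa-1}=\frac{2^{\kappa-1}}{\Gamma(\kappa)},\qquad
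\bbP(A_\infty>r)\sim\frac{(2/r)^\kappa}{\Gamma(\kappa+1)}\quad\text{as }r\to\infty .
\end{equation}
For fixed $s$, $A_s$ has the law at time $s$ of the solution of $\dd V=V\dd B+(1+\frac{1-\kappa}2V)\dd s$ with $V_0=0$. It\^o's formula then gives $\bbE A_s^\kappa=\kappa\int_0^s\bbE A_u^{\kappa-1}\dd u$, so that
\begin{equation}\label{eq:AM}
\bbE A_s^\kappa\sim s\,\kappa\,2^{\kappa-1}/\Gamma(\kappa)\qquad\text{as }s\to\infty .
\end{equation}
Set $c(\kappa):=2^{2\kappa-1}/\Gamma(\kappa)^2$. The definition of $\delta$ is made so that $c(\theta)\gep^\theta=\delta^2/2$.

\begin{proposition}\label{prop:tail}
Let $\kappa$, $L$ and $v>1$ depend on $\beta$, and set $J:=\sigma^2L$. Suppose that
\[
\kappa\to\kappa_\infty\in(0,1),\qquad J\to\infty,\qquad J\beta^\gamma\to0,\qquad\log v=o(J),\qquad Jv^{-\kappa}\to0 .
\]
Then $\bbP(\mu\sigma^4Y_L\ge v)\ge(1-o(1))\,c(\kappa_\infty)\,Jv^{-\kappa}$.
\end{proposition}

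\begin{proof}
By \eqref{eq:m} there is $\kappa_0=\kappa+O(\beta)$ with $m(\kappa_0)=1$. The hypotheses give $v\to\infty$ and $v^{\kappa_0}\sim v^\kappa$. In this proof $A_s$ is defined with the parameter $\kappa_\infty$. We first prove the bound for
\[
\Xi:=\sigma^4\sum_{0<i\le j\le L}e^{S_j-S_i}.
\]

\emph{Step 1: a perpetuity.} Let $V_0:=0$ and $V_n:=e^{X_n}V_{n-1}+\sigma^2=\sigma^2\sum_{i=1}^ne^{S_n-S_i}$. Each $V_n$ is stochastically dominated by $V_\infty:=\sigma^2\sum_{i\ge0}e^{S_i}$. By convexity of $\log m$, we have $m(\lambda)^\ell\le e^{-c(\kappa_0-\lambda)}$ for $\lambda\in[\kappa_0/2,\kappa_0)$. Cutting the series into blocks of length $\ell$ gives
\begin{equation}\label{eq:Vmom}
\bbE V_\infty^\lambda\le C\sum_{q\ge0}m(\lambda)^{q\ell}\le\frac C{\kappa_0-\lambda}.
\end{equation}
The same estimate makes the tail of the series small uniformly in $\beta$. So $V_\infty$ converges in law to $A_\infty$.

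\emph{Step 2: optional stopping.} Fix $r,s>1$. Let $L':=L-\lceil s\sigma^{-2}\rceil$, $T:=\min\{n:V_n\ge v/r\}$ and $p:=\bbP(T\le L')$. We claim that
\begin{equation}\label{eq:hit}
p\ge(1-o(1))\,\kappa_\infty\,\bbE\big[A_\infty^{\kappa_\infty-1}\big]\,J\,(r/v)^{\kappa}.
\end{equation}
The right-hand side tends to zero, so we may assume that $p\to0$.

The conditional expectation of $(V_n-\sigma^2)^{\kappa_0}$ given the past is $V_{n-1}^{\kappa_0}$. By concavity, $V_n^{\kappa_0}-(V_n-\sigma^2)^{\kappa_0}\ge\kappa_0\sigma^2V_n^{\kappa_0-1}$. Therefore
\begin{equation}\label{eq:os}
\kappa_0\sigma^2\sum_{n=1}^{L'}\bbE\big[V_n^{\kappa_0-1};n\le T\big]\le\bbE V_{T\wedge L'}^{\kappa_0}.
\end{equation}
For every $D>0$, each expectation on the left is at least $\bbE\min(V_\infty^{\kappa_0-1},D)-Dp$. So the left-hand side is at least $(1-o(1))\kappa_\infty\bbE[A_\infty^{\kappa_\infty-1}]J$. We split the right-hand side into three parts.
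\begin{itemize}
\item The event $\{T\le L',\,X_T\le\sqrt\beta\}$ contributes at most $(1+o(1))(v/r)^\kappa p$.
\item The event $\{T\le L',\,X_T>\sqrt\beta\}$ contributes $o(1)$. Indeed $\bbE V_n^{\kappa_0}\le n$, and $\bbE[e^{X_1};X_1>\sqrt\beta]$ is smaller than any power of $\beta$.
\item The event $\{T>L'\}$ contributes at most $v^{\kappa_0-\lambda}\bbE V_\infty^\lambda$. With $\lambda=\kappa_0-1/\log v$ this is $O(\log v)=o(J)$, by \eqref{eq:Vmom}.
\end{itemize}
This proves \eqref{eq:hit}.

On $\{T\le L'\}$ we have $\Xi\ge V_T\,\sigma^2\sum_{i=0}^{L-L'}e^{S_{T+i}-S_T}$. The strong Markov property gives $\bbP(\Xi\ge v)\ge p\,(\bbP(A_s>r)-o(1))$. Let $s\to\infty$ and then $r\to\infty$. By \eqref{eq:duf},
\[
\bbP(\Xi\ge v)\ge(1-o(1))\,c(\kappa_\infty)Jv^{-\kappa}.
\]

\emph{Step 3: back to the polymer.} Let $\Xi'$ be the part of $\Xi$ with $j-i<\ell$. For fixed $\eta>0$ we have $\bbP(\Xi'>\eta v)\le CJ/v=o(Jv^{-\kappa})$. If $\Xi\ge v$, then $e^{S_j-S_i}\ge v/J^2$ for some $i\le j$. So, by Proposition~\ref{prop:walk},
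\[
\bbP(\Xi\ge v,\ \cG^c)\le\sum_{0<i\le j\le L}(J^2/v)^{\kappa_0}\,\bbQ_{\kappa_0,(i,j]}(\cG^c)=o(Jv^{-\kappa}).
\]
On $\cG$ we have $\mu\sigma^4Y_L\ge e^{-J\beta^\gamma}(\Xi-\Xi')$. It remains to apply these bounds with $v$ replaced by $(1+2\eta)v$, and to let $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:init}
Let $\kappa=\theta(1+y\delta)$ with $y\in\bbR$ fixed, and let $\eta\in(0,1)$. There is $M$ such that the following holds with $L_0:=\lceil\delta^{-1}\Lambda^2\rceil\ell$. For every $D>0$ and all $\beta$ small enough,
\[
\Up\Big(L_0,(1+\eta)\frac{\delta^2}2,(y-\eta)\delta\Big)
\quad\text{and}\quad
\Low\Big(L_0,(1-\eta)\frac{\delta^2}2,y\delta,\frac D\delta\Big).
\]
\end{proposition}

\begin{proof}
\emph{The lower bound.} Let $w=w_\beta\in[1,e^{D/\delta}]$ be arbitrary, and let $J=\sigma^2L_0$. By \eqref{eq:WY}, the event $W_{L_0}\ge w$ is the event of Proposition~\ref{prop:tail} with $v=wJ^{1/\theta}/\gep$. The hypotheses of that proposition are satisfied, and $Jv^{-\kappa}\sim\gep^\theta w^{-\kappa}$. This gives $\Low$, for any $M$.

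\emph{The upper bound.} Set $b:=\lceil\delta^{-1}\Lambda^2\rceil$ and $\lambda:=\theta(1+(y-\eta)\delta)$. Consider
\[
f(v):=\sum_{q\ge0}e^{3q/b}\,\bbE\varphi(v\Xi_q).
\]
We first show that there are $M$, $C$ and $v_0>0$, independent of $\beta$, such that
\begin{equation}\label{eq:f}
f(v)\le Cv^\lambda\ \text{ for all }v>0,\qquad
f(v)\le\Big(1+\frac\eta2\Big)\frac{Mc(\theta)}{1-\theta}\,v^\lambda\ \text{ for }v\le v_0 .
\end{equation}

Lemma~\ref{lem:frac} gives
\begin{equation}\label{eq:decay}
e^{3q/b}\,\bbE\Xi_q^\lambda\le Ce^{-c\delta q}.
\end{equation}
So the terms with $q>q_*:=\lfloor\delta^{-1}\Lambda^{3/2}\rfloor$ contribute $o(1)v^\lambda$ to $f(v)$. For $q\le q_*$ we have $e^{3q/b}=1+o(1)$. The terms $q=0,1$ are at most $C\min(v,v^\lambda)$, by Proposition~\ref{prop:walk}. For $2\le q\le q_*$, the total contribution of $\cG^c$ is $o(1)v^\lambda$, by Lemma~\ref{lem:frac} and Proposition~\ref{prop:walk}. On $\cG$,
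\[
\Xi_q\le(1+o(1))\,A'\,e^{S_{q\ell}-S_\ell}\,A'',
\]
where
\[
A':=\sigma^2\sum_{0<i\le\ell}e^{S_\ell-S_i},\qquad
A'':=\sigma^2\sum_{q\ell<j\le(q+1)\ell}e^{S_j-S_{q\ell}}.
\]
The three factors are independent, and the law of $A''$ does not depend on $q$. Both $A'$ and $A''$ are bounded in $L^2$ and converge in law to $A_M$, defined with the parameter $\theta$.

Let $\chi(s):=e^{-\lambda s}\varphi(e^s)$. This function has total variation $2$ and integral $1/(\lambda(1-\lambda))$. Since $m(\lambda)\le1$, for every $u>0$
\begin{equation}\label{eq:green}
\sum_{q=1}^{q_*}\bbE\varphi\big(ue^{S_{q\ell}}\big)\le u^\lambda\sum_{q=1}^{q_*}\bbE_{\bbQ_{\lambda,(0,q\ell]}}\chi(\log u+S_{q\ell}).
\end{equation}
By the Berry--Esseen theorem, we may replace $S_{q\ell}$ on the right by a Gaussian variable with the same mean and variance. The total error in the sum is $O(\sum_{q\le q_*}(q\ell)^{-1/2})=O(\sigma\sqrt{q_*})=o(1)$, uniformly in $u$. We are left with a Gaussian random walk whose steps have mean $\theta M/2+o(1)$ and variance $M+o(1)$. For such a walk, the sum over $q\ge1$ of the densities at time $q$ is bounded. It tends at $+\infty$ to the inverse of the mean. Both facts follow from a Riemann sum approximation and are locally uniform in the parameters.

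The last sum in \eqref{eq:green} is therefore bounded, and its upper limit as $u\to0$ and $\beta\to0$ is at most $2/(M\theta^2(1-\theta))$. We take $u=(1+o(1))vA'A''$ and average. This gives the first bound in \eqref{eq:f}, together with
\[
\limsup_{v\to0,\ \beta\to0}\frac{f(v)}{v^\lambda}\le\frac{2\,(\bbE A_M^\theta)^2}{M\theta^2(1-\theta)}.
\]
By \eqref{eq:AM}, the right-hand side is equivalent to $Mc(\theta)/(1-\theta)$ as $M\to\infty$. This proves \eqref{eq:f}.

We now apply Lemma~\ref{lem:cg} with $L=\ell$ and $z=4$, so that $z'=e^{3/b}$. An $\ell$-connected set has no loop longer than $2\ell$. Hence
\begin{equation}\label{eq:WXi}
W_{\ell,q}\le\gep M^{-1/\theta}\,\Xi_q .
\end{equation}
By \eqref{eq:decay}, the operator $T$ multiplies the function $s^\lambda$ by a factor at most $C\gep^\lambda\delta^{-1}\log b=O(\delta\Lambda)=o(1)$. With $v:=\gep(Mb)^{-1/\theta}s$ we obtain
\[
a_{L_0,4}(s)\le b\,\big(f(v)+o(1)v^\lambda\big),\qquad
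bMc(\theta)v^\lambda=(1+o(1))\frac{\delta^2}2s^\lambda .
\]
For $v\le v_0$ this gives the desired bound on $a_{L_0,2}\le a_{L_0,4}$. For $v>v_0$ we have $\delta^2s^\lambda\ge cb\to\infty$. In that case \eqref{eq:sat} gives $a_{L_0,2}(s)\le C(\delta^2s^\lambda)^{1/2}\le\delta^2s^\lambda/2$.
\end{proof}

\section{The critical window: proof of Theorem~\ref{th:main}(3)}\label{sec:window}

For $a>0$ consider the system
\begin{equation}\label{eq:ode}
\dot X=-aP,\qquad\dot P=-XP,\qquad X(0)=y',\qquad P(0)=a/2 .
\end{equation}
The quantity $aP-X^2/2$ is conserved, so $\dot X=-(a^2-y'^2+X^2)/2$. There are two cases of interest.
\begin{itemize}
\item If $y'>a$, then $X(t)$ has a positive limit as $t\to\infty$, and $P(t)\to0$.
\item If $y'<a$, then $X(t)\to-\infty$ and $P(t)/X(t)^2\to1/(2a)$ as $t$ increases to
\[
T(a,y'):=2\int_0^\infty\frac{\dd w}{a^2-2y'w+w^2}.
\]
For $y<1$, this time tends to $2\Phi(y)$ as $(a,y')\to(1,y)$.
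\end{itemize}

Fix a small $\eta>0$. We start from Proposition~\ref{prop:init} and iterate either \eqref{eq:upflow} or \eqref{eq:lowflow}, at the scales $L_n:=b^nL_0$. In the variables $(x_n/\delta,g_n/\delta^2)$, each recursion is an Euler scheme for \eqref{eq:ode} with time step $\delta\log b$ and local error $o(\delta)$. The parameters are $(a,y')=(1+\eta,y-\eta)$ for the upper bound and $(a,y')=(1-\eta,y)$ for the lower bound. Thus, for every $t$ before the blow-up time and $n=\lfloor t/(\delta\log b)\rfloor$,
\begin{equation}\label{eq:euler}
x_n/\delta\to X(t),\qquad g_n/\delta^2\to P(t),\qquad\delta\log L_n\to t .
\end{equation}
The first two convergences are uniform on $[0,t]$. In particular the smallness conditions of Lemmas~\ref{lem:up} and~\ref{lem:low} are satisfied up to step $n$.

\subsection{Upper bound for $y<1$}
Suppose that $\Up(L,g,x)$ holds with $g\le1$ and $|x|\le1/2$. Then $\bbP(W_L>w)\le Cw^{-\theta/2}$ for $w\ge1$. By Lemma~\ref{lem:fv}(1),
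\begin{equation}\label{eq:Fup}
\tf(\beta,h)\le C\,\frac{\log L}L .
\end{equation}
With \eqref{eq:euler} this gives $\limsup\delta\log\tf\le-t$ for every $t<T(1+\eta,y-\eta)$. Letting $\eta\to0$, we get $\limsup\delta\log\tf\le-2\Phi(y)$.

\subsection{Delocalization for $y>1$}
Choose $\eta$ with $y-\eta>1+\eta$. By \eqref{eq:euler} with $t$ large, we reach a step $n_0$ at which $x_*:=x_{n_0}$ is positive and of order $\delta$, and $g_{n_0}\le x_*^2/100$. We claim that for every $n\ge n_0$
\[
x_*/2\le x_n\le x_*,\qquad g_n\le g_{n_0}b^{-(n-n_0)x_*/4}.
\]
If this holds up to $n$, then
\[
x_{n+1}\ge x_*-\frac{2g_{n_0}\log b}{1-b^{-x_*/4}}\ge x_*-\frac{10g_{n_0}}{x_*}\ge\frac{x_*}2 .
\]
Moreover $g_{n+1}\le g_nb^{-x_*/2}(1+O(\delta^{4/3}))\le g_nb^{-x_*/4}$. This proves the claim. So Lemma~\ref{lem:up} can be iterated indefinitely, and \eqref{eq:Fup} gives $\tf=0$.

\subsection{Lower bound for $y<1$}
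Take $\eta<\min(1/20,1-y)$. Choose $t<T(1-\eta,y)$ so close to the blow-up time that $X(t)<0$ and $P(t)>X(t)^2/2$. We follow the flow beyond time $t$ by means of an explicit subsolution. For a large constant $r_*$ and $r\ge r_*$, let $\mathcal P(L,r)$ denote the property
\[
\Low\Big(L,\ \frac4{r^2},\ -\frac3r,\ \frac{3r}\theta+r_*^{3/2}\Big).
\]
By \eqref{eq:euler}, $\mathcal P(L_n,r_0)$ holds with $r_0:=3/|x_n|$, provided that $D$ in Proposition~\ref{prop:init} is large enough.

If $r_*$ is large, $\mathcal P(L,r)$ satisfies the smallness conditions of Lemma~\ref{lem:low} for all $r\ge r_*$. We also have
\[
\frac3r+(1-\eta)\frac{4\log b}{r^2}\ge\frac3{r-\log b},\qquad
\frac4{r^2}\,b^{3/r}\Big(1-\frac{4b}{r^2}\Big)\ge\frac4{(r-\log b)^2}.
\]
So $\mathcal P(L,r)$ implies $\mathcal P(bL,r-\log b)$ as long as $r-\log b\ge r_*$. By iterating we obtain $\mathcal P(L,r)$ for some $r\in[r_*,r_*+\log b)$ and some $L\le L_ne^{r_0}$.

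Now apply Lemma~\ref{lem:fv}(2) with $w=\exp(r_*^{3/2})$ and $p=4r^{-2}w^{-\theta(1-3/r)}$. For $r_*$ large,
\[
\log w-\frac1\theta\log\frac2p=\frac{3r_*^{3/2}}r-\frac1\theta\log\frac{r^2}2\ge C_0+1 .
\]
Hence $\tf\ge c/L$ with $c>0$ independent of $\beta$, and so
\[
\liminf_{\beta\searrow0}\delta\log\tf\ge-t-\frac3{|X(t)|}.
\]
Let $t$ increase to $T(1-\eta,y)$, and then let $\eta\to0$. The right-hand side tends to $-2\Phi(y)$. This completes the proof of Theorem~\ref{th:main}(3) and of Theorem~\ref{th:hc}.\qed

\section{Outside the window: proof of Theorem~\ref{th:main}(1) and (2)}\label{sec:away}

In this section $M=1$.

\subsection{Rare stretches}
Fix $\kappa\in(0,\theta)$. For the lower bound take $L=\lceil\Lambda^2\sigma^{-2}\rceil$, $J=\sigma^2L$ and $v=(D/\gep)^{1/(1-\kappa/\theta)}$, where $D$ is a large constant. By Proposition~\ref{prop:tail} and \eqref{eq:WY}, we have $\bbP(W_L\ge w)\ge p$ with
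\[
w=\gep J^{-1/\theta}v,\qquad p=c(\kappa)Jv^{-\kappa}/2 .
\]
Here $\log w-\theta^{-1}\log(2/p)=\log D+O(1)$. So Lemma~\ref{lem:fv}(2) gives
\[
\tf\ge p/L\ge c\,\sigma^2\gep^{\kappa/(1-\kappa/\theta)}.
\]

For the upper bound fix $\lambda\in(0,\kappa)$. By Lemma~\ref{lem:frac} and \eqref{eq:WXi}, $\sum_q\bbE W_{\ell,q}^\lambda\le C\gep^\lambda$. We split the subsets of $(0,b\ell]$ into maximal $\ell$-connected pieces, as in Lemma~\ref{lem:cg}, and use the subadditivity of $s\mapsto s^\lambda$. This gives
\[
\bbE\big(K_0(\ell)Y_{b\ell}\big)^\lambda\le Cb\,\gep^\lambda\sum_{k\ge0}\Big(C\gep^\lambda\sum_{d=1}^bd^{-\lambda/\theta}\Big)^k .
\]
The ratio of this series is at most $1/2$ if $b=\lfloor c\,\gep^{-\lambda/(1-\lambda/\theta)}\rfloor$ with $c$ small. Jensen's inequality then gives $\bbE\log(1+Y_{b\ell})\le C\Lambda$. By Lemma~\ref{lem:fv}(1), $\tf\le C\Lambda\sigma^2\gep^{\lambda/(1-\lambda/\theta)}$. Letting $\lambda\nearrow\kappa$ proves Theorem~\ref{th:main}(2).\qed

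\subsection{Rounding of the jump}
In view of Theorem~\ref{th:jump} we prove a slightly more general statement. For $u=(u_1,u_2)\in[-1/2,1/2]^2$ let
\[
K^u(n):=\begin{cases}K(n)\,e^{-u_1n\sigma^2/\Lambda}&\text{if }n\le2\ell,\\ K(n)\,e^{-u_2\Lambda}&\text{if }n>2\ell.\end{cases}
\]
A superscript $u$ indicates that $K$ has been replaced by $K^u$. The free energy $\tf^u$ exists, because $K^u$ can be normalized by shifting $h$. Set $\psi_c(t):=t/(1-e^{-2ct})$. Theorem~\ref{th:main}(1) is the case $u=0$ of the next result.

\begin{proposition}\label{prop:rfic}
If $\kappa\Lambda\to-2t\in\bbR$, then $\Lambda\sigma^{-2}\,\tf^u(\beta,h_\beta(\kappa))\to\psi_{1+u_2}(t-u_1)$.
\end{proposition}

\begin{proof}
For $f:[0,T]\to\bbR$ and $c>0$ define the upward truncated variation
\[
U_c(f):=\sup_{k\ge0}\ \sup_{0\le s_1\le t_1\le\dots\le s_k\le t_k\le T}\ \sum_{i=1}^k\big(f(t_i)-f(s_i)-c\big).
\]
For continuous $f$, $U_c(f)$ is finite and convex in $c$. It equals the total push at the upper barrier when $f$ is reflected in $[0,c]$, starting from $0$. If $f$ is a Brownian motion with drift $t$, the reflected process has a stationary density proportional to $e^{2tx}$. The push grows at a rate equal to half the value of this density at $c$. This gives the known formula (see \cite{LM})
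\begin{equation}\label{eq:utv}
\lim_{T\to\infty}\bbE\,U_c(f)/T=\psi_c(t).
\end{equation}

From now on $c:=1+u_2$. Fix $T$, let $N:=\lfloor T\Lambda^2\sigma^{-2}\rfloor$, and set
\[
f_\beta(s):=\Lambda^{-1}S_{\lfloor s\Lambda^2\sigma^{-2}\rfloor}-u_1s,\qquad s\in[0,T].
\]
These functions converge in law to $f(s)=B_s+(t-u_1)s$. We use a coupling in which the convergence is a.s.\ uniform.

Fix a small $\eta>0$ and write $\bar\imath:=i\sigma^2/\Lambda^2$. By Proposition~\ref{prop:walk}, with probability tending to one,
\begin{equation}\label{eq:pieces}
\Lambda^{-1}\log\widehat Z^u_{i,j}\le f_\beta(\bar\jmath)-f_\beta(\bar\imath)+\eta
\qquad\text{for all }0<i\le j\le N,
\end{equation}
and the reverse inequality holds with $-\eta$ whenever $j-i\ge\ell$. For $j-i<\ell$, the bound \eqref{eq:pieces} follows from the $L^p$ bounds of that proposition and a union bound. Moreover
\[
\sigma^4e^{-(c+\eta)\Lambda}\le K^u(n)\le C\sigma^4e^{-c\Lambda}\qquad\text{for }2\ell<n\le N .
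\]

Let $\widetilde Y:=\sigma^4e^{-c\Lambda}Y_N^u$, and cut each set at its long loops. For $k$ pieces there are at most $N^{2k}$ choices of endpoints, and $CN^2\sigma^4\le e^{\eta\Lambda}$. Hence
\[
\widetilde Y\le\sum_{k\ge1}e^{-k\eta\Lambda}\exp\big(\Lambda U_{c-3\eta}(f_\beta)\big)\le\exp\big(\Lambda U_{c-4\eta}(f)\big)
\]
with probability tending to one.

Conversely, take $k\ge1$ and $0<s_1<t_1<\dots<s_k<t_k<T$. Keep the sets with $k$ pieces whose endpoints are within distance $\ell$ of the corresponding sites. There are at least $\ell^{2k}\ge\sigma^{-4k}$ choices of endpoints. So
\[
\Lambda^{-1}\log\widetilde Y\ge\sum_{i=1}^k\big(f(t_i)-f(s_i)-c-2\eta\big)-o(1).
\]
The supremum of $\sum_i(f(t_i)-f(s_i)-c)$ over such families is at least $U_c(f)-c$.

Since $\eta$ is arbitrary and $\log(1/\sigma)=O(\Lambda)$, there is $C_1$, independent of $T$, such that
\[
\bbP\big(|\Lambda^{-1}\log Y_N^u-U_c(f)|>C_1\big)\to0 .
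\]
By the Efron--Stein inequality, the variance of $\log Y^u_N$ is at most $\beta^2N=O(\Lambda^2)$. So $\Lambda^{-1}\log Y_N^u$, being tight, is bounded in $L^2$. It follows that $\Lambda^{-1}\bbE\log Y_N^u$ and $\Lambda^{-1}\bbE\log(1+Y_N^u)$ are eventually within $C_1+1$ of $\bbE U_c(f)$.

For $\beta$ small we have $K^u\le1$ everywhere, and $K^u(n)\ge\beta^C$ for $n\le2N$, with $C$ independent of $T$. So Lemma~\ref{lem:fv}(1) holds for $K^u$, with $C_0\log(2N)$ replaced by $C\Lambda$. Therefore
\[
\limsup_{\beta\searrow0}\Big|\frac\Lambda{\sigma^2}\tf^u-\frac{\bbE U_c(f)}T\Big|\le\frac CT .
\]
We let $T\to\infty$ and use \eqref{eq:utv}.
\end{proof}

\section{The fate of the big jump: proof of Theorem~\ref{th:jump}}\label{sec:jump}

Write $h_*:=-(1-\rho_c)\beta^2/2$ and $h(s):=h_\beta(-2s/\Lambda)=h_*+s\mu\sigma^2/\Lambda$. By Theorem~\ref{th:main}(1) and convexity,
\[
\partial_h\tf(\beta,h(s))\to\rho_c\psi'(s)\qquad\text{locally uniformly in }s .
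\]
The function $s\mapsto h+H'(\partial_h\tf(\beta,h(s)))-h(s)$ is continuous. Its limit $h+H'(\rho_c\psi'(s))$ changes sign at $s=t$. So there are $t_\beta\to t$ such that $\bar h:=h(t_\beta)$ and $\bar\rho:=\partial_h\tf(\beta,\bar h)$ satisfy
\[
h+H'(\bar\rho)=\bar h .
\]
Let $\bar c:=H(\bar\rho)-\bar\rho H'(\bar\rho)$. By concavity,
\begin{equation}\label{eq:tangent}
h\rho+H(\rho)\le\bar h\rho+\bar c\qquad\text{for all }\rho\in[0,1],
\end{equation}
with equality at $\bar\rho$. We also have $\tg(\beta,\rho)\le\tf(\beta,\bar h)-\bar h\rho$, again with equality at $\bar\rho$. Hence \eqref{eq:var} gives
\begin{equation}\label{eq:dual}
\tf_H(\beta,h)=\tf(\beta,\bar h)+\bar c=\big(h\bar\rho+H(\bar\rho)\big)+\big(\tf(\beta,\bar h)-\bar h\bar\rho\big).
\end{equation}

\emph{Proof of (1).} We have $H'(\bar\rho)-H'(\rho_h)=\bar h=O(\beta^2)$, and $H'$ is analytic and not constant. So $\bar\rho-\rho_h=O(\beta^a)$ for some $a>0$. By concavity, the first bracket in \eqref{eq:dual} is then $\tf_H(0,h)+O(\beta^{2+a})$. By Theorem~\ref{th:main}(1), the second bracket is
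\[
-h_*\rho_h+\big(\psi(t)-rt+o(1)\big)\frac{\sigma^2}\Lambda .
\]
This proves (1).

\emph{Proof of (2).} Let $\bP_{N,\omega,\beta,\bar h}$ be the Gibbs measure of the model \eqref{eq:Z} at $\bar h$. By \eqref{eq:tangent}, $\Psi(m,N)e^{hm}\le e^{\bar hm+\bar cN+o(N)}$. Together with the first equality in \eqref{eq:dual}, this shows that $\bbP$-a.s.
\[
\bP^\Psi_{N,\omega,\beta,h}(\,\cdot\,)\le e^{o(N)}\,\bP_{N,\omega,\beta,\bar h}(\,\cdot\,).
\]
It therefore suffices to show that the complement of \eqref{eq:loops} has exponentially small probability under $\bP_{N,\omega,\beta,\bar h}$. By the definition of $K^u$, we have $\bbP$-a.s.
\[
\frac1N\log\bE_{N,\omega,\beta,\bar h}\Big[e^{-u_1\sigma^2\Lambda^{-1}(N-\cL_N)-u_2\Lambda\cN_N}\Big]
\longrightarrow\tf^u(\beta,\bar h)-\tf(\beta,\bar h).
\]
By Proposition~\ref{prop:rfic}, the limit equals $\sigma^2\Lambda^{-1}\big(\psi_{1+u_2}(t-u_1)-\psi(t)+o(1)\big)$ as $\beta\searrow0$. The function $u\mapsto\psi_{1+u_2}(t-u_1)$ is smooth, and its gradient at $0$ is
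\[
-\Big(r,\ \frac{t^2}{2\sinh^2t}\Big).
\]
We apply the exponential Markov inequality with $u=(\pm u_0,0)$ and $u=(0,\pm u_0)$. Here $u_0$ is chosen small in terms of $\eta$, and then $\beta$ is chosen small in terms of $u_0$. Each of the four deviations has a probability that decays exponentially in $N$. This proves (2).\qed

\end{document}
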